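\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\title[Quadratic forms of height two in characteristic 2]{Purely inseparable extensions and the classification of quadratic forms of height two in characteristic 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a field of characteristic $2$. We classify the nonsingular quadratic forms of height two over $F$ in every degree. In particular, we prove Hoffmann's conjecture in characteristic $2$: for all $n\geq 3$, an anisotropic form of dimension $2^n+2^{n-1}$ in $I_q^n(F)$ is the product of a bilinear Albert form and an $(n-2)$-fold quadratic Pfister form. The Pfister factor is obtained from a purely inseparable extension of $F$ which acts on the form by similitudes.
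\end{abstract}

\maketitle

\section{Introduction}

A central question about quadratic forms is how their structure is related to their behavior over extension fields. Sobiech \cite{So} fixes a purely inseparable extension in characteristic $2$ and determines the forms which it splits. Here we go in the opposite direction. We prescribe the splitting behavior of a form, construct a purely inseparable extension from it, and use this extension to determine the form.

The anisotropic forms of height one, i.e.\ those which become hyperbolic as soon as they become isotropic, are the scalar multiples of Pfister forms. Knebusch \cite{Kn} raised the problem of describing the forms of height two, for which exactly one intermediate Witt index occurs. We solve this problem for nonsingular forms over every field of characteristic $2$. In degree $n\geq 3$, the forms of height two are
\begin{itemize}
\item products of a bilinear Albert form and an $(n-2)$-fold Pfister form,
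\item products of a $4$-dimensional bilinear form and an $(n-1)$-fold Pfister form,
\item Pfister neighbors whose complement is similar to an $n$-fold Pfister form.
\end{itemize}
The precise statement is Theorem \ref{main}. Its first case, Theorem \ref{hoff}, is the characteristic $2$ case of Hoffmann's conjecture \cite{Ho} on the forms of dimension $2^n+2^{n-1}$ in $I_q^n(F)$. This is the smallest dimension in $I_q^n(F)$ after that of the Pfister forms.

In characteristic not $2$, forms of height two and degree at most $2$ were treated by Knebusch \cite{Kn}, Fitzgerald \cite{Fi} and Kahn \cite{Kah}. The list above is the expected answer in all degrees, see \cite{Kah} and \cite[Conjecture 7.3]{Sc1}, and Vishik \cite{Vi} proved that it gives the correct dimensions. The case $n=3$ of Hoffmann's conjecture goes back to Pfister \cite{Pf}. The closest earlier work is that of Harvey and Karpenko \cite{HK}. They show in any characteristic that a form as in Hoffmann's conjecture splits over an extension of degree not divisible by $4$, and they obtain the case $n=4$ up to an extension of odd degree. Scully \cite{Sc2} proved the analogue of the conjecture for symmetric bilinear forms in characteristic $2$, using quasilinear forms. For fields of iterated Laurent series see \cite{HOR}. Our method is specific to characteristic $2$, and we make no claim in other characteristics.

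In Section \ref{sec3} we regard a multiple of a bilinear Pfister form as a vector space over a purely inseparable extension $E/F$ and find a criterion for enlarging $E$. In Section \ref{sec4} a computation with Chern classes gives a family of inseparable quadratic splitting fields of a form of height two. In Section \ref{sec5} we use this family to enlarge $E$, first after an extension of odd degree and then over $F$ itself. The classification is deduced in Section \ref{sec6}.

\section{A short review of generic splitting}

Our general reference is \cite{EKM}. Throughout, $F$ has characteristic $2$, and quadratic forms are nonsingular unless we say otherwise. An $n$-fold (quadratic) Pfister form is a form
$$\langle 1,a_1\rangle_b\otimes\ldots\otimes\langle 1,a_{n-1}\rangle_b\otimes[1,c]$$
of dimension $2^n$, where $[1,c]=X^2+XY+cY^2$. Its nonzero scalar multiples are called general Pfister forms and make up the set $GP_n(F)$. They generate the subgroup $I_q^n(F)=I^{n-1}(F)W_q(F)$ of the Witt group. A bilinear Albert form is a form $x\langle y,z,yz,y',z',y'z'\rangle_b$. We write $\sim$ for Witt equivalence and $i_W$ for the Witt index.

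Let $q\neq 0$ be anisotropic. Set $F_0=F$, $q_0=q$, $F_{j+1}=F_j(q_j)$ and $q_{j+1}=(q_{F_{j+1}})_{\an}$. The height of $q$ is the least $h$ with $q_h=0$. Then $q_{h-1}\in GP_n(F_{h-1})$ for some $n$, which is called the degree of $q$. Every Witt index that $q$ attains over an extension of $F$ is attained over one of the $F_j$. We set $i_1(q)=i_W(q_{F(q)})$. The following known results will be used.

\begin{theo}\label{facts}
Let $q$ and $\varphi$ be nonzero anisotropic forms over $F$.
\begin{enumerate}
\item[(i)] {\rm(Springer, \cite[\S 18]{EKM})} An anisotropic quadratic form, singular or not, stays anisotropic over extensions of odd degree.
\item[(ii)] {\rm(\cite{AB}, \cite[\S\S 23, 25]{EKM})} We have $q\in I_q^n(F)$ if and only if $q$ has degree at least $n$. In this case $\dim q\geq 2^n$, and equality implies $q\in GP_n(F)$.
\item[(iii)] {\rm(\cite[\S\S 9, 22, 23]{EKM})} If $q_{F(\varphi)}$ is hyperbolic, then $\dim\varphi\leq\dim q$. If moreover $\varphi$ is a Pfister form, then $q\cong\bb\otimes\varphi$ for a bilinear form $\bb$. An isotropic multiple of an anisotropic Pfister form $\pi$ has Witt index at least $\dim\pi$.
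\item[(iv)] {\rm(\cite[\S 24]{EKM})} Let $\sigma,\sigma'$ be anisotropic general Pfister forms with $i_W(\sigma\perp\sigma')=2^k\geq 2$. Then $\sigma\cong x\bb\otimes\pi$ and $\sigma'\cong x\bb'\otimes\pi$ for some $x\in F^*$, bilinear Pfister forms $\bb,\bb'$ and a $k$-fold Pfister form $\pi$.
\item[(v)] {\rm(Karpenko--Merkurjev, \cite[Theorem 76.5]{EKM})} If $q_{F(\varphi)}$ is isotropic, then $\dim\varphi-i_1(\varphi)\leq\dim q-i_1(q)$.
\item[(vi)] {\rm(Karpenko \cite{Kar1}, in characteristic $2$ Primozic \cite{Pr})} The number $i_1(q)$ is at most the largest power of $2$ dividing $\dim q-i_1(q)$.
\end{enumerate}
\end{theo}

We also need Vishik's gap theorem. We recall how it passes to characteristic $2$.

\begin{lem}\label{gap}
No anisotropic $q\in I_q^n(F)$ satisfies $2^n<\dim q<2^n+2^{n-1}$.
\end{lem}

\begin{proof}
Choose a complete discrete valuation ring with residue field $F$ and fraction field $F'$ of characteristic $0$. Write the Witt class of $q$ as a sum of forms in $GP_n(F)$ and lift their coefficients. By Hensel's lemma, the lifted sum is the sum of a hyperbolic form and a form with reduction $q$. The latter is anisotropic over $F'$ and lies in $I^n(F')$. Now apply the gap theorem in characteristic $0$ (\cite{Vi}, \cite{Kar2}).
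\end{proof}

For an anisotropic form $q$ of height two and degree $n$, we will always write
$$\dim q=2m,\qquad N=2^{n-1},\qquad r=i_1(q)=m-N.$$
Thus the Witt index of $q$ over any extension is $0$, $r$ or $m$. We further set $g=\gcd(r,2N)$, and we let $H$ be the least power of $2$ with $H\geq 2m$.

\begin{lem}\label{dims}
One of the following cases holds:
\begin{enumerate}
\item[(I)] $2m=3N$, $r=g=N/2$ and $H=4N$;
\item[(II)] $2m=4N$, $r=g=N$ and $H=4N$;
\item[(III)] $2m=H-2N$, $r=H/2-2N$, $g=2N$ and $H\geq 8N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $2^t$ be the largest power of $2$ dividing $2N+r$. By Theorem \ref{facts}(vi) we have $r\leq 2^t$. If $2N\nmid r$, then $2^t\mid r$, so $r=2^t\leq N$, and Lemma \ref{gap} gives $r\geq N/2$. If $2N\mid r$, then $2N+r\leq 2r\leq 2^{t+1}$. Since $2N+r$ is an odd multiple of $2^t$, we get $2N+r=2^t\geq 4N$.
\end{proof}

\section{Quadratic forms with an action of a purely inseparable extension}\label{sec3}

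Let $E=F(\sqrt{b_1},\ldots,\sqrt{b_j})$ have degree $d=2^j$, where $j=0$ is allowed. The products $\beta_I=\prod_{i\in I}\sqrt{b_i}$ form an $F$-basis of $E$. Define the $F$-linear map $s:E\to F$ by $s(1)=1$ and $s(\beta_I)=0$ for $I\neq\varnothing$. We set
$$\Lambda=\ker s,\qquad \rho=\langle 1,b_1\rangle_b\otimes\ldots\otimes\langle 1,b_j\rangle_b.$$
For a quadratic form $\varphi$ over $F$, expanding in the basis $\beta_I$ gives $s\circ\varphi_E\cong\rho\otimes\varphi$.

\begin{defi}
Let $q$ be a possibly singular quadratic form on an $F$-vector space $V$. An \emph{$E$-structure} on $q$ is an $E$-vector space structure on $V$, extending the given one, such that $q(ev)=e^2q(v)$ for all $e\in E$ and $v\in V$.
\end{defi}

\begin{lem}\label{structure}
Suppose that $q$ has an $E$-structure. Then its polar form is $s\circ B$ for an alternating $E$-bilinear form $B$ on $V$. If $B$ is nondegenerate, then $q=s\circ\tilde q$ for a quadratic form $\tilde q$ over $E$ with polar form $B$, and $q\cong\rho\otimes\varphi$ for a nonsingular form $\varphi$ over $F$.
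\end{lem}

\begin{proof}
Let $b$ be the polar form of $q$. We have $b(ev,v)=q((1+e)v)+q(v)+q(ev)=0$, and linearizing gives $b(ev,w)=b(v,ew)$. Hence the form $B$ defined by $s(eB(v,w))=b(ev,w)$ for all $e\in E$ is $E$-bilinear and alternating. If it is nondegenerate, let $\varphi$ be the restriction of $q$ to the $F$-span of a symplectic basis, and set $\tilde q=\varphi_E$. The forms $q$ and $s\circ\tilde q$ have the same polar form and agree on all $E$-multiples of the basis vectors. So they are equal.
\end{proof}

Springer's theorem and the Amer--Brumer theorem fail for general systems of quadratic forms. The next two results show that both hold for any system of transfers of one form along a purely inseparable extension of exponent one. In both of them, $M/F$ is a finite extension with $M^2\subset F$, and $\psi$ is a quadratic form on an $M$-vector space $W$.

\begin{lem}\label{springer}
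Let $\Lambda_0\subset M$ be an $F$-subspace and let $L/F$ have odd degree. If $\psi(u)\in\Lambda_0\otimes L$ for some nonzero $u\in W\otimes_FL$, then $\psi(u')\in\Lambda_0$ for some nonzero $u'\in W$.
\end{lem}

\begin{proof}
As $L/F$ is separable, $L$ is spanned over $F$ by squares. Hence $\psi(u)=\sum c_iz_i^2$ with $c_i\in\Lambda_0$ and $z_i$ in the field $M\otimes_FL$. We may take the $c_i$ linearly independent over $M^2$. By Springer's theorem over $M$, the equation $\psi(u')=\sum c_i(z_i')^2$ has a nontrivial solution over $M$. Independence gives $u'\neq0$, and the right hand side lies in $\Lambda_0$ because $M^2\subset F$.
\end{proof}

\begin{pro}\label{amer}
Let $\lambda_0,\ldots,\lambda_l,\mu_1,\ldots,\mu_k:M\to F$ be $F$-linear. Suppose that the form $(\lambda_0+x_1\lambda_1+\ldots+x_l\lambda_l)\circ\psi$ and the forms $\mu_i\circ\psi$ have a nontrivial common zero over the rational function field $F(x_1,\ldots,x_l)$. Then all the forms $\lambda_i\circ\psi$ and $\mu_i\circ\psi$ have a nontrivial common zero over $F$.
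\end{pro}

\begin{proof}
It suffices to treat $l=1$. Indeed, this case over the field $F(x_1,\ldots,x_{l-1})$ removes $x_l$ and adds $\lambda_l$ to the list of the $\mu_i$.

So let $u\in W[x]$ be a common zero which is divisible by no nonconstant polynomial in $F[x]$. Let $t$ be its degree and $u_t$ its leading coefficient. With $h=\lambda_1(\psi(u))$ we have $\lambda_0(\psi(u))=xh$, hence $\deg h<2t$. Thus $\lambda_1$ and all $\mu_i$ vanish on $\psi(u_t)$. If $\lambda_0$ does too, we are done. Otherwise $\deg h=2t-1$, so $h$ has an irreducible factor $f$ of odd degree. The reduction of $u$ modulo $f$ is a nontrivial common zero of all the forms over $F[x]/(f)$. Now apply Lemma \ref{springer} to the common kernel of the given linear maps.
\end{proof}

For the rest of this section, let $q=s\circ\tilde q$ be a nonsingular form with an $E$-structure. Take $a\in F\setminus E^2$ and set $M=E(\alpha)$ with $\alpha^2=a$. On $W_a=V\otimes_EM$ we have
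$$\tilde q(x+y\alpha)=\tilde q(x)+a\tilde q(y)+B(x,y)\alpha\qquad(x,y\in V).$$
We define
\begin{equation}\label{AD}
A(x+y\alpha)=q(x)+aq(y)\in F,\qquad D(x+y\alpha)=B(x,y)\in E.
\end{equation}
Thus $\tilde q(u)\in\Lambda$ if and only if $A(u)=D(u)=0$. We call such a vector \emph{null}, and we call an $M$-subspace null if all its vectors are. The line spanned by a null vector is null. The form $B$ vanishes on a null subspace $U$, because $\Lambda$ contains no nonzero $M$-subspace. Hence $U$ is maximal if and only if every null vector in $U^\perp$ lies in $U$.

\begin{lem}\label{enlarge}
Let $q$ be anisotropic and let $U\subset W_a$ be a null subspace. Then $x+y\alpha\mapsto y$ maps $U$ injectively to $V$ and induces an $M$-structure on the restriction of $q$ to the image. In particular, if $U$ has half the dimension of $W_a$, then $q$ has an $M$-structure.
\end{lem}

\begin{proof}
For $x+y\alpha\in U$ we have $q(x)=aq(y)$ and $B(x,y)=0$. The first equation gives injectivity. The vector $(e+e'\alpha)(x+y\alpha)$ is mapped to $ey+e'x$, and $q(ey+e'x)=(e+e'\alpha)^2q(y)$.
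\end{proof}

\begin{theo}\label{key}
There is a field extension $K/F$ such that $i_W(q_K)=d\cdot\dim_MU$ for every maximal null subspace $U\subset W_a$.
\end{theo}

\begin{proof}
Take variables $x=(x_I)_{I\neq\varnothing}$ and set
$$z=\alpha+\sum_{I\neq\varnothing}x_I\beta_I\in M(x),\qquad K=F(x)(z).$$
We have $z^2\in F(x)$ and $z\notin E(x)$, so $E\otimes_FK=M(x)$. Thus $q_K$ is the form $s_K\circ\tilde q$ on $W_a\otimes_MM(x)$, where $s_K$ is the $K$-linear extension of $s$. Explicitly,
\begin{equation}\label{sK}
s_K(e+e'\alpha)=s(e)+\sum_{I\neq\varnothing}x_Is(e'\beta_I)+z\,s(e')\qquad(e,e'\in E(x)).
\end{equation}

The values of $\tilde q$ on $U\otimes M(x)$ are linear combinations of elements of $\Lambda$ with coefficients in $M(x)^2\subset K$. So this space is totally isotropic for $q_K$. Its dimension over $K$ is $d\cdot\dim_MU$, and its orthogonal space is $U^\perp\otimes M(x)$. Write $U^\perp=U\oplus W'$. It remains to show that $q_K$ is anisotropic on $W'\otimes M(x)$.

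Suppose it is not. By \eqref{sK} and Proposition \ref{amer}, there is a nonzero $u\in W'$ such that $\tilde q(u)=e+e'\alpha$ satisfies $s(e)=0$ and $s(e'\beta_I)=0$ for all $I$, including $I=\varnothing$. Then $e'=0$ and $u$ is null. This contradicts the maximality of $U$.
\end{proof}

\section{Inseparable quadratic splitting fields of forms of height two}\label{sec4}

In this section, $q$ is an anisotropic form of height two on $V$, with polar form $b$. After scaling $q$, we fix $v\in V$ with $q(v)=1$. We also fix a nonzero subspace $V_1\subset V$ which is orthogonal to $v$ and does not contain $v$, and we set $\PP=\PP(V_1)$. All schemes are quasi-projective over $F$, varieties are integral, and $\Ch$ denotes the Chow group modulo $2$. Bundles on $\PP$ and the class $\ell=c_1(\cO(1))$ keep their names after pull-back.

Let $\cK=\cO\oplus\cO(-1)$ be the algebra in which a section $w$ of $\cO(-1)\subset V_1\otimes\cO$ has square $q(w)$. The form $q$ extends to a $\cK$-valued quadratic form on $\cW=V\otimes_F\cK$.

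Let $y$ be a point of a $\PP$-scheme, with residue field $\kappa$, and let $w\in V_1\otimes\kappa$ represent its image in $\PP$. The fiber of $\cK$ at $y$ is $K_y=\kappa[\alpha]$ with $\alpha^2=q(w)$, and we have $q(w+v\alpha)=0$. If $q_\kappa$ is anisotropic, then $q(w)$ is not a square in $\kappa$, so $K_y$ is a field over which $q$ has Witt index $r$ or $m$. We call $y$ \emph{good} if $q_\kappa$ is anisotropic and this index is $r$. Otherwise we call $y$ \emph{bad}. We want to find bad points of $\PP$, and we will do so by computing modulo them.

Let $G_k$ be the projective $\PP$-scheme of subbundles of $\cW$ of rank $2k$ which are stable under $\cK$ and on which $q$ vanishes. Let $Q$ be the projective quadric of $q$, and set $Z=(\PP\times Q)\sqcup G_m$. For a $\PP$-scheme $X$ we define
$$R(X)=\Ch(X)/J(X),\qquad J(X)=\operatorname{im}\big(\Ch(X\times_\PP Z)\to\Ch(X)\big).$$
Proper push-forward, flat pull-back and Chern classes act on the groups $R(X)$.

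By Primozic \cite{Pr}, the ring $\Ch(X)$ of a smooth scheme carries a total Steenrod operation $S=\sum S^i$. It is a ring endomorphism, commutes with pull-backs, and satisfies $S(x)=x+x^2$ for $x\in\Ch^1(X)$.

\begin{lem}\label{R}
\begin{enumerate}
\item[(i)] $J(X)$ is spanned by the classes of the subvarieties with bad generic point.
\item[(ii)] If an open subscheme $X'\subset X$ contains all good points, then $R(X)\to R(X')$ is an isomorphism.
\item[(iii)] If $X$ is smooth, then $J(X)$ is an ideal which is stable under $S$.
\end{enumerate}
\end{lem}

\begin{proof}
A bad point of $X$ lifts to $X\times_\PP Z$ with the same residue field. All points of $X\times_\PP Z$ are bad, and by Springer's theorem a good point stays good over an extension of odd degree. This proves (i), and (ii) follows by localization.

For (iii), embed $Z$ in some $\PP^l$, so that $X\times_\PP Z$ is closed in $X\times\PP^l$. The kernel $J'$ of restriction to its complement is an $S$-stable ideal of $\Ch(X)[\eta]/(\eta^{l+1})$. The group $J(X)$ consists of the coefficients of $\eta^l$ in the elements of $J'$. Hence it is an ideal and contains all coefficients of these elements. If $\sum x_i\eta^i\in J'$, then $\sum S(x_i)\eta^i(1+\eta)^i\in J'$, and induction on $i$ gives $S(x_i)\in J(X)$.
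\end{proof}

By (ii), Chern classes may be computed near the good points. There every $\cK$-stable subbundle of $\cW$ is locally a free direct summand over $\cK$, by Nakayama's lemma. There we also have $q(w)\neq0$, so multiplication gives an isomorphism
\begin{equation}\label{twist}
\cL(-1)\cong\cL\qquad\text{for every $\cK$-module }\cL.
\end{equation}
Ranks and Chern classes always refer to the underlying $\cO$-modules.

\begin{lem}\label{constant}
Let $Y$ be a variety over $\PP$, and let $\cU_1,\cU_2\subset\cW$ be given by two $\PP$-morphisms $Y\to G_r$. Then $c(\cU_1)\cap[Y]=c(\cU_2)\cap[Y]$ in $R(Y)$.
\end{lem}

\begin{proof}
We may assume that the generic point is good, since otherwise $[Y]=0$. We may replace $Y$ by a projective birational modification, so that any given subspace of the generic fiber extends to a subbundle. We may also remove closed sets of bad points.

The generic fibers $U_1,U_2$ are maximal totally isotropic subspaces. For $u\in U_2\setminus U_1$, the span of $u$ and $U_1\cap u^\perp$ is another such subspace. It meets $U_1$ in a hyperplane and meets $U_2$ in a larger space than $U_1$ does. By induction we may therefore assume that $U_1\cap U_2$ is a hyperplane of $U_1$, and that it extends to a subbundle $\cU_0$. Set $\cW'=\cU_0^\perp/\cU_0$ and $\cL_i=\cU_i/\cU_0$. The $\cL_i$ are isotropic invertible $\cK$-submodules of $\cW'$, and $\cW'$ has Witt index $1$ at every good point. After a blow-up, the zero scheme of the map $\cL_2\to\cW'/\cL_1$ is a Cartier divisor $\Delta$ on $Y$.

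Near a good point $y$, choose generators $u_i$ of $\cL_i$ and an equation $\delta$ of $\Delta$. Then
$$u_2=\mu u_1+\delta z$$
with $\mu\in\cK$, where $u_1$ and $z$ are $K_y$-independent in the fiber at $y$. We claim that $b(u_1,u_2)$ is $\delta^2$ times a unit of $\cK$. If $\delta(y)\neq0$, then $b(u_1,u_2)$ is a unit, since the fiber contains no totally isotropic plane. If $\delta(y)=0$, then $\mu$ is a unit, and $q(u_2)=0$ gives $\mu b(u_1,z)=\delta q(z)$. So $z$ is orthogonal to $u_1$ in the fiber, and for the same reason $q(z)$ is a unit. Now $b(u_1,u_2)=\delta^2q(z)/\mu$ proves the claim.

The projection $\cK\to\cO(-1)$ identifies $\mathcal{H}om_\cK(\cL_1,\cK)$ with $\cL_1^\vee(-1)$. Using \eqref{twist}, near the good points we get
$$\cL_2\cong\mathcal{H}om_\cK(\cL_1,\cK)\otimes\cO(-2\Delta)\cong\cL_1^\vee\otimes\cO(-2\Delta).$$
Hence $c(\cL_1)=c(\cL_2)$ modulo $2$, and the lemma follows.
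\end{proof}

\begin{pro}\label{family}
Assume $\dim\PP\geq 2m-g$. Then $\PP$ contains a closed subvariety $Y$ of codimension $2m-g$ and of odd degree, with generic point $y$, such that $q$ is anisotropic over $F(Y)$ and hyperbolic over $K_y$.
\end{pro}

\begin{proof}
Let $\cU$ be the tautological bundle on $G_r$. Let $G\subset G_r$ be the open subscheme where $\cU$ is locally a free direct summand over $\cK$. It contains all good points. It is the Weil restriction, along the finite flat map $\operatorname{Spec}\cK\to\PP$, of the Grassmannian of totally isotropic $r$-dimensional subspaces of $q$. Hence $G$ is smooth over $\PP$ by \cite[\S 7.6]{BLR}.

At the generic point of $\PP$, choose a totally isotropic subspace of dimension $r$ containing $w+v\alpha$. The closure $T$ of the corresponding point of $G_r$ has a projective birational morphism $p:T\to\PP$.

\textbf{Step 1:} \emph{In $R(G)$, the class $c(\cU)$ is a polynomial in $\ell$, and}
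\begin{equation}\label{vanish}
c_i(\cU)=0\ \text{ for }i\geq 2r,\qquad c_i(-\cU)=0\ \text{ for }i>2N.
\end{equation}
The scheme $G\times_\PP T$ is smooth over $T$ and is projective and birational over $G$. Apply Lemma \ref{constant} to the two projections on each of its components and push forward to $G$. By flat base change, $c(\cU)\in R(G)$ is the pull-back of $p_*(c(\cU)\cap[T])\in R(\PP)$. So it is a polynomial in $\ell$.

On $T$, the vector $w+v\alpha$ is a nowhere vanishing section of $\cU(1)$. By \eqref{twist} we get $c_{2r}(\cU)\cap[T]=0$ in $R(T)$, which gives the first part of \eqref{vanish}. The projection $\cU\to V\otimes\cO$ is injective on the fibers at good points, because $q(x\alpha)=0$ implies $q(x)=0$. Its cokernel has rank $2m-2r=2N$, which gives the second part.

\textbf{Step 2:} \emph{We have $c(\cU)=(1+\ell)^k$ in $R(G)$ for some $0\leq k<H$.}
By the splitting principle, Wu's formula holds:
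$$S^t(c_j)=\binom{j-1}{t}c_{j+t}+\text{(a sum of products of lower Chern classes)}.$$
Consider a bundle on $G$ whose total Chern class in $R(G)$ is a polynomial in $\ell$ different from $1$. Let $c_i=\ell^i$ be its first nonzero Chern class of positive degree. Suppose that $i$ is not a power of $2$, and let $t$ be the largest power of $2$ dividing $i$. Then $\binom{i-t-1}{t}$ is odd, so $c_i=S^t(c_{i-t})=0$ by Lemma \ref{R}(iii). This is a contradiction. So $i$ is a power of $2$, and adding $i$ copies of $\cO(1)$ kills $c_i$ without changing the lower classes. Starting from $\cU$ and repeating this, we arrive at total Chern class $1$. Since $(1+\ell)^H=1$, the claim follows.

\textbf{Step 3:} \emph{We have $\ell^{2m-g}=0$ in $R(G)$.}
Suppose not. In every case of Lemma \ref{dims} we have $r<H/2\leq 2m-g$. Thus $1+\ell$ has multiplicative order exactly $H$. The bundle $\cU\oplus\cO(1)^{\oplus(H-k)}$ has total Chern class $1$, and twisting it by $\cO(1)$ gives $c(\cU(1))=(1+\ell)^{2r-k}$. By \eqref{twist} we obtain $2k\equiv 2r \bmod H$. Hence $k=r$ or $k=r+H/2$.

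In cases (I) and (II), $r$ is a power of $2$ with $r\leq N$, and $2m-g=2N+r$. If $k=2N+r$, then $c_{2N+r}(\cU)\neq0$. If $k=r$, then $c(-\cU)=(1+\ell)^{4N-r}$, and $c_{2N+r}(-\cU)\neq 0$ because $\binom{4N-r}{2N+r}$ is odd.

In case (III) we have $2m-g=2r=H-4N$. If $k=r+H/2=H-2N$, then $c_{2r}(\cU)\neq0$ because $\binom{H-2N}{H-4N}$ is odd. If $k=r$, then $c(-\cU)=(1+\ell)^{H/2+2N}$, so $c_{H/2}(-\cU)\neq0$, where $H/2>2N$.

Each of these conclusions contradicts \eqref{vanish}.

\textbf{Step 4:} By Step 3, $\ell^{2m-g}\cap[T]=0$ in $R(G_r)=R(G)$. Pushing forward gives $\ell^{2m-g}=0$ in $R(\PP)$. By Lemma \ref{R}(i), there is a subvariety $Y\subset\PP$ of codimension $2m-g$ and odd degree with bad generic point. Every projective birational modification of $Y$ has a zero-cycle of odd degree, namely the top power of $\ell$. As $Q$ has none, there is no rational map from $Y$ to $Q$. So $q_{F(Y)}$ is anisotropic, and since $y$ is bad, $q$ is hyperbolic over $K_y$.
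\end{proof}

\section{Pfister factors of forms of height two}\label{sec5}

We keep the notation of Section \ref{sec4} and assume in addition that $q$ has an $E$-structure, with $d$, $s$, $\Lambda$ and $B$ as in Section \ref{sec3}. We now choose $V_1$ to be an $E$-linear complement of $Ev$ in $\{x\in V\mid B(v,x)=0\}$, and we assume $d<m$. Then
$$\dim\PP=2m-2d-1.$$
The bundle $\cW$ is a module over $E\otimes\cK$, and the formulas \eqref{AD} define quadratic maps
$$A:\cW\to\cO,\qquad D:\cW\to E\otimes\cO(-1).$$
The two components of the $\cK$-valued form $q$ on $\cW$ are $A$ and $s\circ D$.

Let $\kappa/F$ be an extension such that $q_\kappa$ is anisotropic, for instance an extension of odd degree. Let $w\in V_1\otimes\kappa$ represent a $\kappa$-point of $\PP$, and set $a=q(w)$. For $e,e'\in E\otimes\kappa$ we have $e^2+a(e')^2=q(ev+e'w)$, which vanishes only for $e=e'=0$. So $E\otimes\kappa$ is a field, $a$ is not a square in it, and the fiber of $\cW$ is the space $W_a$ attached to $q_\kappa$. It contains the null vector $w+v\alpha$. By Theorem \ref{key}, its maximal null subspaces all have the same dimension over $\kappa$, and this dimension is $2r$ or $2m$. In the second case we call the point \emph{split}. By Lemma \ref{enlarge}, a split $F$-point gives an $E(\sqrt a)$-structure on $q$.

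We will use the following construction twice. Let $X$ be a variety over $\PP$, and let $\cU\subset\cW$ be a null subbundle on $X$, i.e.\ a subbundle which is stable under $E\otimes\cK$ and on which $A$ and $D$ vanish. If $\cU$ has rank $2m$, then every closed point of odd degree is split. Suppose that it has rank $2r$. The polar form of $s\circ D$ is a perfect pairing with values in $\cO(-1)$, so the orthogonal $\cU^\perp$ is a subbundle. Since $\cU$ is stable under $E\otimes\cK$, this is also its orthogonal with respect to $B$. Hence $A$ and $D$ descend to
$$\cE=\cU^\perp/\cU\neq 0.$$
By the preceding paragraph, we have the following criterion.
\begin{itemize}
\item[$(*)$] A closed point of $X$ of odd degree is split if and only if the fiber of $\cE$ at this point contains a nonzero null vector. In this case the fiber contains a null subspace of half its dimension.
\end{itemize}

\begin{pro}\label{odd}
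If $4d\leq g$, then $\PP$ has a split point over an extension of odd degree.
\end{pro}

\begin{proof}
Take $Y$ as in Proposition \ref{family}. We have $\dim Y=g-2d-1\geq d-1$. Choose a maximal null subspace of the generic fiber of $\cW$ on $Y$, and extend it to a null subbundle $\cU$ on a projective birational modification $X$ of $Y$. Since $X$ has a closed point of odd degree, we may assume that $\cU$ has rank $2r$.

The generic fiber of $\cE$, with the $K_y$-valued form $(A,s\circ D)$, is Witt equivalent to $q_{K_y}$. So it is hyperbolic and contains a nonzero vector on which $A$ and $s\circ D$ vanish. After a further modification of $X$, the $F(Y)$-line spanned by this vector extends to a line subbundle $\cN\subset\cE$. Then $A$ vanishes on $\cN$, and the restriction of $D$ to $\cN$ is a section of the bundle
$$\Lambda\otimes\cN^{\otimes-2}\otimes\cO(-1).$$
This bundle has rank $d-1$, and its top Chern class is $\ell^{d-1}$ modulo $2$. Therefore the class $\ell^{\dim X}\cap[X]$, which has odd degree, is represented modulo $2$ by a cycle on the zero locus of the section. So this locus contains a closed point of odd degree. By $(*)$, this point is split.
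\end{proof}

\begin{pro}\label{descent}
If $\PP$ has a split point over an extension of odd degree, then it has a split $F$-point.
\end{pro}

\begin{proof}
Let $\nu$ be the least odd degree of an extension $L/F$ with a split $L$-point, and suppose $\nu>1$. Write $L=F[t]/(f)$, and let $\theta\in\PP^1$ be the closed point defined by $f$. Lift the coordinates of the split point to polynomials of degree less than $\nu$ and remove their common factor. This gives a morphism $\PP^1\to\PP$ of degree $\epsilon<\nu$ for which $\theta$ is split. In this proof, twists refer to $\PP^1$.

A maximal null subspace over $F(t)$ extends to a null subbundle $\cU$ on $\PP^1$. Its rank is $2r$, because no rational point is split. The action of $E$ makes $\cW$, $\cU$ and $\cE$ vector bundles on $\PP^1_E$. There $D$ is a nonsingular quadratic form with values in $\cO(-\epsilon)$. It is hyperbolic on $\cW$ by \eqref{AD}, so it is generically hyperbolic on $\cE$.

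By $(*)$, the fiber of $\cE$ at $\theta$ contains a null subspace of half its dimension. Let $\cE'\subset\cE$ be the sheaf of sections whose value at $\theta$ lies in this subspace. Both $A$ and $D$ vanish at $\theta$ on such sections, so we obtain quadratic forms
$$A/f:\cE'\to\cO_{\PP^1_F}(-\nu),\qquad D/f:\cE'\to\cO_{\PP^1_E}(-\epsilon-\nu).$$
The second one is nonsingular. Indeed, if $\cE$ has rank $2j$ on $\PP^1_E$, then passing to $\cE'$ multiplies the determinant of the polar form near $\theta$ by $f^{2j}$, and dividing the form by $f$ cancels this factor.

Write $\cE'\cong\bigoplus\cO(-k_i)$ on $\PP^1_E$. By nonsingularity, the average of the $k_i$ is $(\epsilon+\nu)/2$. If $2k_i<\epsilon+\nu$ for some $i$, then $D$ vanishes on the corresponding summand for degree reasons. Otherwise all $k_i$ are equal to $(\epsilon+\nu)/2$. Then $D/f$ is a form with constant coefficients, and it is isotropic over $E$ because it is isotropic over $E(t)$. In both cases we find a nowhere vanishing section
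$$u\in H^0(\cE'(k))\quad\text{with}\quad D(u)=0\quad\text{and}\quad 2k\leq\epsilon+\nu.$$

Now $A(u)/f$ is a section of $\cO_{\PP^1_F}(2k-\nu)$, where $2k-\nu$ is odd and at most $\epsilon$. Whether or not this section is zero, it vanishes at a closed point $\theta'$ of odd degree less than $\nu$. Near $\theta'$ we have $\cE'=\cE$. So $u(\theta')$ is a nonzero null vector of $\cE$, and $\theta'$ is split by $(*)$. This contradicts the choice of $\nu$.
\end{proof}

\begin{theo}\label{divisor}
Let $q$ be an anisotropic form of height two with $g\geq2$. Then $q$ has an $E$-structure with $[E:F]=g/2$. In particular, $q$ is a multiple of a bilinear Pfister form of dimension $g/2$.
\end{theo}

\begin{proof}
Start with $E=F$. As long as $[E:F]\leq g/4$, Propositions \ref{odd} and \ref{descent} give a split $F$-point, and Lemma \ref{enlarge} doubles the degree of $E$. The last statement is Lemma \ref{structure}.
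\end{proof}

\section{The classification of forms of height two}\label{sec6}

In cases (I) and (II), one more step is needed to pass from the bilinear Pfister factor to a quadratic one.

\begin{lem}\label{close}
Let $q$ be an anisotropic form of height two with $r=g\geq 2$. Then there is a general Pfister form $\sigma$ of dimension $4r$ with $i_W(q\perp\sigma)>2r$.
\end{lem}

\begin{proof}
It suffices to embed a subspace of $V$ of dimension $2r+1$ isometrically into such a $\sigma$, because the graph of the embedding is totally isotropic in $q\perp\sigma$.

Take an $E$-structure with $[E:F]=r/2$ and any $F$-point $w$ of the space $\PP$ of Section \ref{sec5}. Set $a=q(w)$ and $M=E(\sqrt a)$, so that $[M:F]=r$. The space $W_a$ contains a null subspace of dimension $2$ over $M$. By Lemma \ref{enlarge}, there is a subspace $U\subset V$ of dimension $2r$ on which $q$ has an $M$-structure. Since $\dim_MU=2$, the alternating form of Lemma \ref{structure} on $U$ is nondegenerate or zero.

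In the first case $q|_U$ is a general Pfister form by Lemma \ref{structure}. Choose nonzero vectors $u\in U$ and $z\in U^\perp$. Then $U\oplus Fz$ embeds into $\sigma=\langle 1,q(z)/q(u)\rangle_b\otimes q|_U$.

In the second case $q(\mu_1u_1+\mu_2u_2)=x(\mu_1^2+c\mu_2^2)$ for an $M$-basis $u_1,u_2$ of $U$ and some $x,c\in F^*$. Anisotropy gives $c\notin M^2$. So we can identify $U$ with the field $M'=M(\sqrt c)$ in such a way that $q(\mu)=x\mu^2$. Choose $z\in V$ such that the linear form $s'=b(\,\cdot\,,z)$ is nonzero on $U$, and define
$$\sigma(\mu,\mu')=x\mu^2+s'(\mu\mu')+q(z)(\mu')^2\qquad\text{on }M'\oplus M'.$$
This is a nonsingular form with an $M'$-structure of dimension $2$, hence a general Pfister form by Lemma \ref{structure}. Its restriction to $M'\oplus F$ is isometric to the restriction of $q$ to $U\oplus Fz$.
\end{proof}

\begin{theo}\label{hoff}
Let $F$ be a field of characteristic $2$, let $n\geq3$, and let $q\in I_q^n(F)$ be anisotropic of dimension $2^n+2^{n-1}$. Then
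$$q\cong\mathfrak a\otimes\pi$$
for a bilinear Albert form $\mathfrak a$ and an $(n-2)$-fold quadratic Pfister form $\pi$ over $F$.
\end{theo}

\begin{proof}
Since $\dim q$ is not a power of $2$, the form $q_{F(q)}$ is not hyperbolic. By Lemma \ref{gap}, its anisotropic part has dimension $2^n$. So $q$ has height two and degree $n$, and $r=g=N/2\geq2$.

Take $\sigma\in GP_n(F)$ as in Lemma \ref{close}. The form $\sigma'=(q\perp\sigma)_{\an}$ lies in $I_q^n(F)$ and has dimension less than $3N$. By Lemma \ref{gap}, it is zero or lies in $GP_n(F)$. Since $q\sim\sigma\perp\sigma'$ and $\dim q=3N$, both $\sigma$ and $\sigma'$ are nonzero and anisotropic, and $i_W(\sigma\perp\sigma')=2^{n-2}$. By Theorem \ref{facts}(iv), we have
$$\sigma\cong x\langle 1,y,z,yz\rangle_b\otimes\pi,\qquad\sigma'\cong x\langle1,y',z',y'z'\rangle_b\otimes\pi$$
with an $(n-2)$-fold Pfister form $\pi$. Thus $q\sim x\langle y,z,yz,y',z',y'z'\rangle_b\otimes\pi$. The dimensions agree, so the two forms are isometric.
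\end{proof}

\begin{theo}\label{main}
Let $F$ be a field of characteristic $2$ and let $n\geq2$. An anisotropic nonsingular quadratic form $q$ over $F$ has height two and degree $n$ if and only if one of the following holds.
\begin{enumerate}
\item[(I)] $n\geq3$ and $q\cong\mathfrak a\otimes\pi$ for a bilinear Albert form $\mathfrak a$ and an $(n-2)$-fold Pfister form $\pi$; or $n=2$ and $q$ has dimension $6$ and trivial Arf invariant.
\item[(II)] $q\cong\bb\otimes\pi$ for a $4$-dimensional bilinear form $\bb$ and an $(n-1)$-fold Pfister form $\pi$, and $q\notin GP_{n+1}(F)$.
\item[(III)] $q\perp\sigma\in GP_t(F)$ for some $\sigma\in GP_n(F)$ and some $t\geq n+2$.
\end{enumerate}
\end{theo}

\begin{proof}
A form in the list lies in $I_q^n(F)$ and is not a general Pfister form. Over $F(q)$ its anisotropic part has dimension at most $2^n$. This follows from Lemma \ref{gap} in case (I), from Theorem \ref{facts}(iii) in case (II), and from the hyperbolicity of isotropic Pfister forms in case (III). So $q$ has height two and degree $n$.

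Conversely, let $q$ have height two and degree $n$. We go through the cases of Lemma \ref{dims}. Case (I) is clear for $n=2$ and is Theorem \ref{hoff} for $n\geq 3$.

\textbf{Case (II):} We first note that an anisotropic form $\varphi$ of dimension $3N$ over a field $K$ is never congruent modulo $I_q^{n+1}(K)$ to a form $\tau\in GP_n(K)$. For hyperbolic $\tau$ this is Theorem \ref{facts}(ii). For anisotropic $\tau$, the same result would make $\varphi$ hyperbolic over $K(\tau)$. Then $\varphi$ would be a multiple of $\tau$, although $2N\nmid 3N$.

Take $\sigma\in GP_{n+1}(F)$ as in Lemma \ref{close} and set $\sigma'=(q\perp\sigma)_{\an}$. Then $\dim\sigma'<4N$ and $\sigma'\equiv q\bmod I_q^{n+1}(F)$, so $\sigma'$ has degree $n$. Suppose $\sigma'\notin GP_n(F)$. Over a suitable field $K$ of its generic splitting tower, $\varphi=(\sigma'_K)_{\an}$ has height two and degree $n$. By Lemma \ref{dims}, $\dim\varphi=3N$.

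Over any field where $q$ is isotropic, it is Witt equivalent to a general $n$-fold Pfister form. By our first observation, $q_K$ is therefore anisotropic and $\varphi$ is isotropic over $K(q)$. Moreover $q_K\notin I_q^{n+1}(K)$, so $i_1(q_K)=N$. Theorem \ref{facts}(v) now gives $4N-N\leq 3N-N/2$, which is false.

Hence $\sigma'\in GP_n(F)$. From $q\sim\sigma\perp\sigma'$ we see that $\sigma$ is anisotropic and $i_W(\sigma\perp\sigma')=N$. By Theorem \ref{facts}(iv), we have $\sigma\cong x\langle1,y,z,yz\rangle_b\otimes\pi$ and $\sigma'\cong x\langle 1,y'\rangle_b\otimes\pi$ for an $(n-1)$-fold Pfister form $\pi$. Thus $q\cong x\langle y,z,yz,y'\rangle_b\otimes\pi$.

\textbf{Case (III):} By Theorem \ref{divisor}, we have $q\cong\rho\otimes\varphi$ with a bilinear $(n-1)$-fold Pfister form $\rho$. Let $c$ represent the Arf invariant of $\varphi$ and set $\pi=\rho\otimes[1,c]$. Then $q\equiv\pi\bmod I_q^{n+1}(F)$, so $\pi$ is anisotropic. By Theorem \ref{facts}(ii), $q$ is hyperbolic over every extension of $F(\pi)$ over which it is isotropic. Since $\dim q$ is not a power of $2$, the form $q_{F(\pi)}$ cannot be anisotropic of height one. So it is hyperbolic, and $q\cong\bb\otimes\pi$, where $\dim\bb$ is odd. With $x=\det\bb$ we get
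$$\psi:=q\perp x\pi\in I_q^{n+2}(F),\qquad\dim\psi=H\geq 2^{n+2}.$$

Let $K/F$ be any extension. If $q_K$ is isotropic, then $\dim(\psi_K)_{\an}\leq4N$, so $\psi_K$ is hyperbolic. If $q_K$ is anisotropic, then $(\psi_K)_{\an}$ is nonzero and becomes hyperbolic over $K(q)$. Its dimension is then at least $\dim q=H-2N$, so $i_W(\psi_K)<\dim\pi$. As $\psi$ is a multiple of $\pi$, Theorem \ref{facts}(iii) shows that $\psi_K$ is anisotropic. Thus $\psi$ is anisotropic of height one, i.e.\ a general Pfister form.
\end{proof}

\begin{rem}
(i) For $n=1$, Lemma \ref{dims} and the proof of case (III) give the familiar answer. The forms of height two are the anisotropic $4$-dimensional forms with nontrivial Arf invariant and the forms as in (III).

(ii) The essential use of characteristic $2$ is in Section \ref{sec3}. A bilinear Pfister factor of any dimension comes from the action of a field $E$, and this is what makes $D$ a single quadratic form over $E$ in the proof of Proposition \ref{descent}.
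\end{rem}

\section*{Notes}
Several ingredients have classical models. Quadratic forms with values modulo a subgroup such as $\Lambda$ go back to Tits and Bak. Proposition \ref{amer} extends the Amer--Brumer theorem on pairs of forms \cite[\S 17]{EKM} to the systems considered here. The groups $R(X)$ are in the spirit of Vishik's isotropic Chow groups, and the use of Steenrod operations to restrict splitting behavior follows Vishik \cite{Vi} and Karpenko \cite{Kar1}. The degree reduction in Proposition \ref{descent} combines the idea of Springer's proof with Harder's treatment of quadratic forms on the line.

\end{document}
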